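# Strong subadditivity of analytic capacity, capacitability, and the Cauchy capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that analytic capacity is strongly subadditive: $\gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F)$. Consequently it is a Choquet capacity, and all Borel sets are capacitable. We then prove that analytic capacity equals Cauchy capacity on every compact set. We also give an exact formula for continuous analytic capacity in terms of $\gamma$, and deduce that it too is strongly subadditive.

## 1. Introduction

The *analytic capacity* of a compact set $K\subset\mathbb C$ is
$$\gamma(K)=\sup|f'(\infty)|,\qquad f'(\infty)=\lim_{z\to\infty}z\,(f(z)-f(\infty)),$$
where $f$ is holomorphic on $\hat{\mathbb C}\setminus K$, $f(\infty)=0$ and $|f|\le1$. Requiring also that $f$ be continuous and bounded by $1$ on all of $\mathbb C$ gives the *continuous analytic capacity* $\alpha(K)$. Write $\mathcal C\sigma(z)=\int (z-w)^{-1}d\sigma(w)$. The *Cauchy capacity* $\gamma_c(K)$ is the supremum of $|\sigma(K)|$ over complex measures $\sigma$ on $K$ with $|\mathcal C\sigma|\le1$ off $K$. Clearly $\gamma_c\le\gamma$.

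For an arbitrary set $E$, define $\gamma(E)$ and $\alpha(E)$ as suprema over compact subsets, and put $\gamma^*(E)=\inf\{\gamma(U):U\supset E\text{ open}\}$. A normal families argument gives $\gamma^*=\gamma$ on compact sets.

### Previous results

Vitushkin [Vi] asked whether $\gamma(E\cup F)\le C(\gamma(E)+\gamma(F))$. Tolsa proved this [T1], as well as its analogue for $\alpha$ [T2]. His work also gives $\gamma\le C\gamma_c$, and
$$\gamma(\{|R|\ge1\})\le C\sum|a_j|\qquad\text{for }R(z)=\sum\frac{a_j}{z-p_j}.\tag{1.1}$$
Motivated by semiadditivity, Younsi asked whether a version of (1.1) holds for the individual components of the lemniscate. Pouliasis and Ransford [PR] showed that it does not. We are concerned with the exact forms of the underlying questions.

* **Subadditivity**, that is, $C=1$ in Vitushkin's inequality. This was known for two continua (Smith; Suita [Su]) and was studied in [YR]. Zhong [Z] recently proved it when one set is connected, and proved strong subadditivity when one set lies on a line. A very recent preprint of Sarkar [Sa] announces $\gamma(E\cup F)\le\gamma(E)+\gamma(F)$ for all compact sets. (Our comparison is with this stated main theorem; we have not seen the full text.)
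* **Continuity from below.** Younsi [Y2, Problem 6.11] asked whether $\gamma(K_n)\uparrow\gamma(K)$ when compact sets $K_n$ increase to a compact set $K$. Zhong [Z] proved this when $K$ has $\sigma$-finite length and its rectifiable part has finite length.
* **The equality $\gamma=\gamma_c$** [Y1, Question 1.1]. This is known for sets of finite Painlevé length (Havinson [H]), for the classes treated in [Y1], and for Zhong's class above.

### New results

**Theorem A.** *For all compact sets $E,F\subset\mathbb C$,*
$$\gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F).$$

**Theorem B.** *The set function $\gamma^*$ is a strongly subadditive Choquet capacity. In particular, $\gamma^*(E_n)\uparrow\gamma^*(E)$ whenever $E_n\uparrow E$, and $\gamma^*$ is countably subadditive. Every Borel set, and more generally every Suslin set, satisfies $\gamma(E)=\gamma^*(E)$.*

**Theorem C.** *For every compact set $K$, $\gamma_c(K)=\gamma(K)$. This remains true if the measures defining $\gamma_c$ are required to satisfy $|\mathcal C\sigma|\le1$ almost everywhere in $\mathbb C$.*

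**Theorem D.** *For every compact set $K$,*
$$\alpha(K)=\min\{\gamma(K\setminus\Lambda):\Lambda\text{ a Borel set of }\sigma\text{-finite length}\}.$$
*The minimum is attained by a countable union of rectifiable curves. On Borel sets, $\alpha$ is strongly subadditive and continuous along increasing sequences, hence countably subadditive.*

Theorem C yields an exact counterpart of (1.1): analytic capacity can be read off from the residues of rational lemniscates.

**Corollary E.** *Let $K$ be compact. Let $r_\varepsilon(K)$ be the infimum of $\sum|a_j|$ over the rational functions $R(z)=\sum a_j/(z-p_j)$, $p_j\notin K$, with $K\subset\{|R-1|\le\varepsilon\}$. Then $r_\varepsilon(K)\uparrow\gamma(K)$ as $\varepsilon\downarrow0$.*

The proof of Theorem A is self-contained. It uses neither Tolsa's theorem nor [Sa] or [Z]. Theorem B then follows from Choquet's theory. Theorems C and D also use theorems of Tolsa and David–Léger, which are stated in Section 6.

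### Method and credit

We replace a set by a smooth density $m\ge0$ and maximize $|g'(\infty)|$ subject to $|\bar\partial g|\le m(1-|g|^2)$. The extremal function is $v/u$, where $(u,v)$ solves a linear system. The first variation of the extremal value is $|u|^2-|v|^2$. The main point is that this function decreases pointwise when $m$ increases. We prove this by making a competitor out of a solution with one pole and one zero.

The system belongs to the Bers–Vekua theory [Ve], and is familiar from Davey–Stewartson scattering. An argument like that of Lemma 2.1 appears in [AP]. Our extremal value is a smooth relative of quantities used by Murai [Mu] and Melnikov [Me], and its first variation is the analogue of Smith's slope [Sm]. The comparison in Section 3 was suggested by a correlation inequality for plane rotators [MMP]. Section 5 adapts Vitushkin's localization scheme [Vi] and an argument of Davie [D].

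### Conventions

Let $\lambda$ be area measure divided by $\pi$. We identify a function $h$ with the distribution $h\lambda$. Then $\bar\partial\mathcal C\sigma=\sigma$, and
$$f'(\infty)=\langle\bar\partial f,1\rangle\tag{1.2}$$
for locally integrable $f$ that are holomorphic in a neighbourhood of $\infty$ in $\hat{\mathbb C}$.

If $h$ is bounded with compact support, then $\mathcal Ch$ is Hölder continuous and vanishes at $\infty$. For continuous functions with bounded $\bar\partial$-derivative, the product rule and the chain rule with a holomorphic outer function hold, by mollification.

We write $\|\cdot\|$ for the supremum norm of a function or the total variation of a measure. Length is the Hausdorff measure $\mathcal H^1$.

## 2. The capacity of a density

For $M\in L^\infty(\mathbb C)$ with compact support, consider the system
$$\bar\partial u=M\bar v,\qquad\bar\partial v=M\bar u.\tag{2.1}$$
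It is real-linear. If $(u,v)$ is a solution, so are $(v,u)$ and $(cu,\bar cv)$ for $c\in\mathbb C$.

**Lemma 2.1.** *There is exactly one solution of (2.1) that is continuous on $\hat{\mathbb C}$ and equals $(1,0)$ at $\infty$. It satisfies $|v|<|u|$ everywhere, and $f=v/u$ satisfies*
$$|\bar\partial f|=|M|\,(1-|f|^2).\tag{2.2}$$

*Proof.* Suppose that $\psi$ is continuous on $\hat{\mathbb C}$ and $\bar\partial\psi=\pm M\bar\psi$. Put $w=\mathcal C(\pm M\bar\psi/\psi)$, with the quotient taken to be $0$ where $\psi=0$. Then $\psi e^{-w}$ is entire and bounded, so
$$\psi=\psi(\infty)e^{w}.\tag{2.3}$$
Applied to $u\pm v$, this shows that a continuous solution of (2.1) vanishing at $\infty$ is zero.

The real-linear operator $L_M(u,v)=(\mathcal C(M\bar v),\mathcal C(M\bar u))$ is compact on $C(\hat{\mathbb C})^2$. We have just shown that $I-L_M$ is injective, so it is invertible. The required solution is $(I-L_M)^{-1}(1,0)$.

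For $|c|=1$, the function $\psi=cu+\bar cv$ satisfies $\bar\partial\psi=M\bar\psi$ and $\psi(\infty)=c$. By (2.3) it has no zeros. As $c$ is arbitrary, $|u|\ne|v|$ everywhere, and so $|v|<|u|$ by continuity. Finally, $\bar\partial f=M(|u|^2-|v|^2)/u^2$, which gives (2.2). ∎

Let $\mathcal M$ be the cone of nonnegative functions in $C_c^\infty(\mathbb C)$. For $m\in\mathcal M$, let $(u,v)$ be the solution in Lemma 2.1 with $M=m$. It is smooth by elliptic regularity. Define
$$\Gamma(m)=v'(\infty),\qquad s_m=|u|^2-|v|^2>0.$$
Applying (1.2) to $uv$ gives
$$\Gamma(m)=\int m\,(|u|^2+|v|^2)\,d\lambda.$$

**Lemma 2.2.** *Let $m\in\mathcal M$. Let $g$ be continuous on $\hat{\mathbb C}$ with $g(\infty)=0$ and $|g|\le1$. If $\bar\partial g$ is a function satisfying $|\bar\partial g|\le m(1-|g|^2)$, then $|g'(\infty)|\le\Gamma(m)$.*

*Proof.* By (1.2),
$$g'(\infty)=(gu^2)'(\infty)=\int(u^2\bar\partial g+2m\,gu\bar v)\,d\lambda.$$
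The integrand has modulus at most
$$m\big(|u|^2-|gu|^2+2|gu||v|\big)\le m\,(|u|^2+|v|^2).\qquad∎$$

**Lemma 2.3.** *For every open set $U$,*
$$\gamma(U)=\sup\{\Gamma(m):m\in\mathcal M,\ \operatorname{supp}m\subset U\}.$$

*Proof.* The function $v/u$ shows that $\Gamma(m)\le\gamma(\operatorname{supp}m)$.

Conversely, let $h$ be admissible for $\gamma(K)$, where $K\subset U$ is compact, and set $h=0$ on $K$. Let $0<r<1$, and let $g$ be the convolution of $rh$ with a radial mollifier of small support. Then $g$ is smooth, $|g|\le r$, and $g=rh$ outside a compact subset of $U$. Choose $m\in\mathcal M$, supported in $U$, with $m\ge|\bar\partial g|/(1-r^2)$. Lemma 2.2 gives $r|h'(\infty)|\le\Gamma(m)$. ∎

## 3. Strong subadditivity

**Proposition 3.1.** *For $m,n\in\mathcal M$ and $a\in\mathbb C$,*
$$\frac{d}{dt}\Big|_{t=0^+}\Gamma(m+tn)=\int n\,s_m\,d\lambda,\qquad\frac{d}{dt}\Big|_{t=0^+}s_{m+tn}(a)\le0.$$

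*Proof.* **Step 1: a reciprocity formula.** Suppose that, for $i=1,2$,
$$\bar\partial X_i=m\bar Y_i+A_i,\qquad\bar\partial Y_i=m\bar X_i+B_i.$$
Here the *sources* $A_i,B_i$ are compactly supported measures, the functions $X_i,Y_i$ are locally integrable and holomorphic at $\infty$, and at least one of the two pairs is smooth. The terms of $\bar\partial(X_1Y_2-Y_1X_2)$ that contain $m$ add up to
$$m\,(\bar Y_1Y_2-Y_1\bar Y_2+X_1\bar X_2-\bar X_1X_2),$$
which is purely imaginary. Hence (1.2) gives
$$\operatorname{Re}\,(X_1Y_2-Y_1X_2)'(\infty)=\operatorname{Re}\int(Y_2A_1-X_2B_1+X_1B_2-Y_1A_2).\tag{3.1}$$

The solution $(I-L_{m+tn})^{-1}(1,0)$ depends smoothly on $t$ in $C(\hat{\mathbb C})^2$. Its derivative $(\dot u,\dot v)$ at $t=0$ vanishes at $\infty$ and has sources $(n\bar v,n\bar u)$. It is smooth by elliptic regularity. Applying (3.1) to $(u,v)$ and $(\dot u,\dot v)$ proves the first formula.

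**Step 2: a solution with a pole at $a$.** Write
$$[X,Y]=\begin{pmatrix}X&Y\\ \bar Y&\bar X\end{pmatrix}.$$
This matrix has determinant $|X|^2-|Y|^2$, and
$$[X,Y][c,d]=[cX+\bar dY,\ dX+\bar cY],\qquad[X,Y]^{-1}=\frac{[\bar X,-Y]}{|X|^2-|Y|^2}.$$
In particular, right multiplication by a constant matrix $[c,d]$ preserves the solutions of (2.1).

Apply Lemma 2.1 with $M=m\,(z-a)/(\bar z-\bar a)$. The matrix of the resulting solution has positive determinant everywhere. Multiplying it on the right by a constant matrix, we obtain a continuous solution $(p,q)$ for this $M$ with
$$(p,q)(a)=\big(\overline{v(a)},\overline{u(a)}\big).$$
Its determinant is negative at $a$, hence everywhere. Put $P=p/(z-a)$ and $Q=q/(z-a)$. These functions vanish at $\infty$, are smooth off $a$, and satisfy
$$\bar\partial P=m\bar Q+\overline{v(a)}\,\delta_a,\qquad\bar\partial Q=m\bar P+\overline{u(a)}\,\delta_a.$$
Also $|P|<|Q|$ on $\mathbb C\setminus\{a\}$.

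Apply (3.1) with second pair $(P,Q)$, and with first pair $(cu,\bar cv)$ and then $(\bar cv,cu)$. This gives $\operatorname{Re}(cQ'(\infty))=s_m(a)\operatorname{Re}c$ and $\operatorname{Re}(cP'(\infty))=0$ for all $c\in\mathbb C$. Thus
$$P'(\infty)=0,\qquad Q'(\infty)=s_m(a).\tag{3.2}$$
Next apply (3.1) to $(P,Q)$ and $(\dot u,\dot v)$. The left side is zero, so
$$\frac{d}{dt}\Big|_{t=0^+}s_{m+tn}(a)=2\operatorname{Re}(\bar u\dot u-\bar v\dot v)(a)=2\int n\operatorname{Re}(P\bar u-Q\bar v)\,d\lambda.$$
It remains to prove that
$$\operatorname{Re}(P\bar u-Q\bar v)(b)\le0\qquad\text{for every }b\ne a.\tag{3.3}$$

**Step 3: a competitor.** Define constants $x,y$ and functions $U,V$ by
$$[x,y]=[P(b),Q(b)]^{-1}[u(b),v(b)],\qquad[U,V]=[u,v]-[P,Q][x,y].$$
Then
$$x=\frac{\bar Pu-Q\bar v}{|P|^2-|Q|^2}(b),\qquad V=v-yP-\bar xQ.\tag{3.4}$$
Off $a$, the pair $(U,V)$ is a smooth solution of (2.1) with $M=m$. It is $O(|z-a|^{-1})$ near $a$, vanishes at $b$, and equals $(1,0)$ at $\infty$.

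Let $\rho(z)=(z-a)/(z-b)$. The pair $(\rho U,\rho V)$ is bounded, and off $\{a,b\}$ it solves (2.1) with $M=m\rho/\bar\rho$. By boundedness, the equations hold across $a$ and $b$ in the sense of distributions. The pair therefore has bounded $\bar\partial$-derivative and extends continuously to $\hat{\mathbb C}$. So it is the solution in Lemma 2.1 for this $M$.

Since $|M|=m$, Lemma 2.1 shows that $g=(\rho V)/(\rho U)$ satisfies the hypotheses of Lemma 2.2. By (3.2) and (3.4),
$$|\Gamma(m)-\bar x\,s_m(a)|=|V'(\infty)|=|g'(\infty)|\le\Gamma(m).$$
Hence $\operatorname{Re}x\ge0$. The denominator in (3.4) is negative, so (3.3) follows. ∎

Integrating the second assertion along segments in $\mathcal M$ gives $0<s_{m'}\le s_m\le s_0=1$ whenever $m\le m'$. Integrating the first assertion then gives, for $m,m',n\in\mathcal M$ with $m\le m'$,
$$0\le\Gamma(m'+n)-\Gamma(m')\le\Gamma(m+n)-\Gamma(m)\le\int n\,d\lambda.\tag{3.5}$$

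**Proof of Theorem A.** Let $U\supset E$ and $V\supset F$ be bounded open sets. Let $m,m_0\in\mathcal M$ be supported in $U\cup V$ and $U\cap V$ respectively. By a partition of unity, $m=m_1+m_2$ with $m_1,m_2\in\mathcal M$ supported in $U$ and $V$ respectively. By (3.5) and Lemma 2.3,
$$\begin{aligned}\Gamma(m)+\Gamma(m_0)&\le\Gamma(m_0+m_1+m_2)+\Gamma(m_0)\\&\le\Gamma(m_0+m_1)+\Gamma(m_0+m_2)\le\gamma(U)+\gamma(V).\end{aligned}$$
Taking suprema gives $\gamma(U\cup V)+\gamma(U\cap V)\le\gamma(U)+\gamma(V)$. Now take the infimum over $U$ and $V$. ∎

**Proof of Theorem B.** Choquet's extension and capacitability theorems ([C]; see also [DM, Chapter III]) state the following. Suppose that a finite, increasing, strongly subadditive function on the compact subsets of $\mathbb C$ agrees on compact sets with its outer extension. Then the outer extension is strongly subadditive and continuous along arbitrary increasing sequences, and the inner and outer extensions agree on Suslin sets. Theorem A supplies the one hypothesis that was missing for $\gamma$. ∎

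## 4. The capacity of a measure

Fix nonnegative smooth radial mollifiers $\phi_k$, supported in $\{|z|\le1/k\}$, with $\int\phi_k\,d\lambda=1$. Fix also a free ultrafilter $\omega$ on $\mathbb N$. For a finite positive measure $\mu$ with compact support, put
$$\Gamma[\mu]=\lim_{k\to\omega}\Gamma(\mu*\phi_k).$$
The ultrafilter only serves to take all limits consistently. By (3.5), for such measures $\mu\le\mu'$ and $\nu$,
$$0\le\Gamma[\mu'+\nu]-\Gamma[\mu']\le\Gamma[\mu+\nu]-\Gamma[\mu]\le\|\nu\|.\tag{4.1}$$

**Lemma 4.1.** (a) *For each $\mu$ there is a complex measure $\sigma$ on $\operatorname{supp}\mu$ with $\sigma(\mathbb C)=\Gamma[\mu]$ and $|\mathcal C\sigma|\le1$ a.e.*

(b) *If $\sigma$ is a compactly supported complex measure with $|\mathcal C\sigma|\le1$ a.e., then $|\sigma(\mathbb C)|\le\sup_{t>0}\Gamma[\,t|\sigma|\,]$.*

*Proof.* (a) Let $f_k$ be the function $v/u$ for the density $\mu*\phi_k$, and put $\sigma_k=\bar\partial f_k$. Then $\sigma_k(\mathbb C)=\Gamma(\mu*\phi_k)$ and $|\mathcal C\sigma_k|=|f_k|<1$. Also $|\sigma_k|\le\mu*\phi_k$ by (2.2). Pass to a subsequence along which $\Gamma(\mu*\phi_k)\to\Gamma[\mu]$ and $\sigma_k$ converges weak-* to some $\sigma$. Then $\mathcal C\sigma_k\to\mathcal C\sigma$ as distributions, so $\sigma$ has the stated properties.

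(b) Let $0<r<1$, $t=(1-r^2)^{-1}$ and $g=r\,(\mathcal C\sigma)*\phi_k$. Then
$$|\bar\partial g|\le|\sigma|*\phi_k\le(t|\sigma|*\phi_k)(1-|g|^2).$$
Lemma 2.2 gives $r|\sigma(\mathbb C)|\le\Gamma(t|\sigma|*\phi_k)$ for every $k$. ∎

For a bounded Borel set $E$, put
$$\beta(E)=\sup\{\Gamma[\mu]:\mu(\mathbb C\setminus E)=0\}.$$
By (4.1) and the inner regularity of measures, we may restrict to $\mu$ with $\operatorname{supp}\mu\subset E$. Lemma 4.1(a) then shows that $\beta(E)\le\gamma(E)$, and that Theorem C will follow from $\beta(K)=\gamma(K)$.

**Lemma 4.2.** *If $\beta=\gamma$ on each of two bounded Borel sets $E_1,E_2$, then $\beta(E_1\cup E_2)=\gamma(E_1\cup E_2)$.*

*Proof.* Let $\operatorname{supp}\mu_i\subset E_i\subset U_i$, with $U_i$ bounded and open. For large $k$, $n_i=\mu_i*\phi_k$ is supported in $U_i$. Given $m\in\mathcal M$ supported in $U_1\cup U_2$, write $m=m_1+m_2$ with $m_i\in\mathcal M$ supported in $U_i$. By (3.5),
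$$\begin{aligned}\Gamma(m)-\Gamma(n_1+n_2)&\le\Gamma(n_1+n_2+m_1+m_2)-\Gamma(n_1+n_2)\\&\le\sum_i\big(\Gamma(n_i+m_i)-\Gamma(n_i)\big)\le\sum_i\big(\gamma(U_i)-\Gamma(n_i)\big).\end{aligned}$$
Let $k\to\omega$, take the supremum over $m$, and then take the infimum over the $U_i$. We obtain
$$\gamma(E_1\cup E_2)-\beta(E_1\cup E_2)\le\sum_i\big(\gamma^*(E_i)-\Gamma[\mu_i]\big).$$
By Theorem B, $\gamma^*(E_i)=\gamma(E_i)=\beta(E_i)$. So the right side can be made arbitrarily small. ∎

We shall split an arbitrary compact set into two pieces to which this lemma applies. One has $\sigma$-finite length. The other is handled by continuous Cauchy transforms.

## 5. From a comparison to an exact inequality

Let $\mathcal L$ be the algebra of those $f\in L^\infty(\mathbb C)$ for which $S(f):=\operatorname{supp}\bar\partial f$ is compact and $f(\infty)=0$. For $\varphi\in C_c^\infty(\mathbb C)$, Vitushkin's localization operator is
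$$T_\varphi f=\varphi f-\mathcal C(f\bar\partial\varphi).$$
It maps $\mathcal L$ to itself, preserves continuity, and satisfies
$$\bar\partial T_\varphi f=\varphi\,\bar\partial f,\qquad\|T_\varphi f\|\le C\big(\|\varphi\|+\operatorname{diam}(\operatorname{supp}\varphi)\,\|\bar\partial\varphi\|\big)\|f\|.\tag{5.1}$$

For compact $K$, let $\mathcal A(K)$ consist of the continuous $g\in\mathcal L$ for which $\bar\partial g$ is a finite measure supported on $K$. It is invariant under every $T_\varphi$. It is also an algebra, since mollification gives $\bar\partial(gh)=g\bar\partial h+h\bar\partial g$. Put
$$\alpha_c(K)=\sup\{|g'(\infty)|:g\in\mathcal A(K),\ \|g\|\le1\}.$$

**Proposition 5.1.** *Let $\mathcal B$ be a subalgebra of $\{f\in\mathcal L:S(f)\subset K\}$ that is invariant under every $T_\varphi$. Suppose that there is a constant $C_0$ with the following property.*

(H) *For each $f\in\mathcal B$ and each open $U\supset S(f)$, there is $g\in\mathcal A(K)$ with $S(g)\subset U$, $g'(\infty)=f'(\infty)$ and $\|g\|\le C_0\|f\|$.*

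*Then $|f'(\infty)|\le\alpha_c(K)\|f\|$ for every $f\in\mathcal B$.*

*Proof.* In this proof, constants $C$ depend only on $C_0$.

**Step 1: matching two coefficients.** Let $f\in\mathcal B$ with $\|f\|\le1$, and suppose that $S(f)$ lies in an open disc $B$. We claim that there is $g\in\mathcal A(K)$ with $S(g)\subset B$, $\|g\|\le C$ and $f-g=O(z^{-3})$ at $\infty$.

The first two Laurent coefficients of $f$ are $\langle\bar\partial f,1\rangle$ and $\langle\bar\partial f,z\rangle$. Let $\mathcal G=\{g\in\mathcal A(K):S(g)\subset B,\ \|g\|\le1\}$. The coefficient pairs of the members of $\mathcal G$ form a convex balanced set $W\subset\mathbb C^2$, and so $\overline W\subset2W$. By the separation theorem, it suffices to prove
$$|\langle\bar\partial f,\ell\rangle|\le CN,\qquad N:=\sup_{g\in\mathcal G}|\langle\bar\partial g,\ell\rangle|,\tag{5.2}$$
for each polynomial $\ell(z)$ of degree at most one. For constant $\ell$ this follows from (H). Otherwise, after translating the plane and multiplying $\ell$ by a constant, we may assume that $\ell(z)=z$.

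Choose a smooth $\chi$ supported in $\{1/2<|z|<2\}$ such that the functions $\chi_j(z)=\chi(2^{-j}z)$, $j\in\mathbb Z$, sum to $1$ off the origin. Put
$$c_j=\langle\bar\partial f,z\chi_j\rangle=-\int fz\,\bar\partial\chi_j\,d\lambda.$$
Then $|c_j|\le C4^j$, and $c_j=0$ for large $j$. The same estimate for the cutoff $1-\sum_{j>J}\chi_j$, with $J\to-\infty$, shows that $\langle\bar\partial f,z\rangle=\sum_jc_j$.

Apply (H) to $T_{2^{-j}z\chi_j}f$. We get $h_j\in\mathcal A(K)$ with
$$\|h_j\|\le C,\qquad h_j'(\infty)=2^{-j}c_j,\qquad S(h_j)\subset B\cap\{2^{j-1}<|z|<2^{j+1}\}.$$
Fix a smooth $\eta$, supported in $\{1/4<|z|<4\}$ and equal to $1$ on $\{1/2\le|z|\le2\}$. Put $\eta_j(z)=\eta(2^{-j}z)$ and $g_j=T_{2^j\eta_j/z}h_j$. By (5.1),
$$g_j\in C\mathcal G,\qquad\langle\bar\partial g_j,z\rangle=c_j.$$
If $N=0$, all the $c_j$ therefore vanish and (5.2) holds. So assume $N>0$.

If $|\zeta|\notin[2^{j-3},2^{j+3}]$, put $\varphi(z)=\eta_j(z)/(z(\zeta-z))$. Then (5.1) gives $\|T_\varphi g_j\|\le C4^{-j}$, and hence
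$$|g_j(\zeta)|=\big|\langle\bar\partial g_j,(\zeta-z)^{-1}\rangle\big|=|\langle\bar\partial T_\varphi g_j,z\rangle|\le CN4^{-j}.$$
For each $\zeta$, this applies to all but at most seven indices $j$. So the finite sum
$$G=\sum_{4^j\ge N,\ c_j\ne0}\frac{\bar c_j}{|c_j|}\,g_j$$
has norm at most $C$. It follows that $\sum_{4^j\ge N}|c_j|=\langle\bar\partial G,z\rangle\le CN$. Also $\sum_{4^j<N}|c_j|\le CN$, because $|c_j|\le C4^j$. This proves (5.2).

**Step 2: bounded approximation.** Let $f\in\mathcal B$ and $\delta>0$. Take a smooth partition of unity $(\varphi_i)$ subordinate to the discs $B_i$ of radius $\delta$ centred at the points $z_i\in\delta\mathbb Z^2$, with $|\nabla\varphi_i|\le C/\delta$. Then $f=\sum T_{\varphi_i}f$, where the sum is over the discs that meet $K$.

Step 1 and the maximum principle give $g_i\in\mathcal A(K)$ with
$$|T_{\varphi_i}f-g_i|\le C\|f\|\min\big(1,\delta^3|z-z_i|^{-3}\big)\quad\text{a.e.}$$
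Summing gives
$$\Big|f-\sum_ig_i\Big|\le C\|f\|\min\big(1,\delta/\operatorname{dist}(z,K)\big)\quad\text{a.e.}$$
Letting $\delta\to0$, we obtain $f_k\in\mathcal A(K)$ with $\|f_k\|\le C\|f\|$ and $f_k\to f$ locally uniformly off $K$.

**Step 3: removing the constant.** By the Hahn–Banach theorem in $C_0(\mathbb C)$, there is a measure $\tau$ with $\|\tau\|=\alpha_c(K)$ and
$$g'(\infty)=\int g\,d\tau\qquad(g\in\mathcal A(K)).\tag{5.3}$$
Put $\psi=1+\mathcal C\tau\in L^1_{\rm loc}$. For bounded $h$ with compact support, Fubini's theorem gives
$$\int h\psi\,d\lambda=(\mathcal Ch)'(\infty)-\int\mathcal Ch\,d\tau.\tag{5.4}$$
If $h$ vanishes off $K$, then $\mathcal Ch\in\mathcal A(K)$ and the right side is zero. Thus $\psi=0$ a.e. on $K$.

For $g\in\mathcal A(K)$, apply (5.3) to $T_\varphi g$, and apply (5.4) to $h=g\bar\partial\varphi$. This gives $\int\varphi g\,d\tau=-\int g\psi\,\bar\partial\varphi\,d\lambda$, that is,
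$$\bar\partial(g\psi)=g\tau\qquad(g\in\mathcal A(K)).\tag{5.5}$$

Let $f\in\mathcal B$, with approximants $f_k$ from Step 2. Since $\psi=0$ a.e. on $K$, we have $f_k\psi\to f\psi$ in $L^1_{\rm loc}$. By (5.5), the bounded sequence $(f_k)$ converges weak-* in $L^\infty(|\tau|)$ to the unique $\tilde f$ satisfying $\bar\partial(f\psi)=\tilde f\tau$. Moreover,
$$\|\tilde f\|_{L^\infty(|\tau|)}\le C\|f\|,\qquad f'(\infty)=\int\tilde f\,d\tau.$$

Let $h\in\mathcal B$ have approximants $h_l$. Apply (5.5) to $f_kh_l$, and let $k\to\infty$ and then $l\to\infty$. We get $\bar\partial(fh\psi)=\tilde f\tilde h\tau$. So the map $f\mapsto\tilde f$ is multiplicative, and
$$\|\tilde f\|^n_{L^\infty(|\tau|)}\le C\|f\|^n\qquad\text{for all }n\ge1.$$
Therefore $\|\tilde f\|_{L^\infty(|\tau|)}\le\|f\|$, and $|f'(\infty)|\le\|\tau\|\,\|f\|$. ∎

## 6. Removing countably many curves

Let $\gamma_+(K)$ be the supremum of $\|\nu\|$ over positive measures $\nu$ on $K$ with $|\mathcal C\nu|\le1$ a.e. Define $\alpha_+(K)$ in the same way, requiring in addition that $\mathcal C\nu$ agree a.e. with a continuous function. The curvature of $\nu$ is
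$$c^2(\nu)=\iiint r(x,y,z)^{-2}\,d\nu(x)\,d\nu(y)\,d\nu(z),$$
where $r(x,y,z)$ is the circumradius, taken to be infinite for degenerate triples. We write $D(x,r)$ for a disc.

We use the following published results. All constants are absolute, and $K$ is compact.

* **(F1)** (Tolsa [T1].) $\gamma(K)\le C_1\gamma_+(K)$.
* **(F2)** (Tolsa [T2].) $\alpha(K)\le C\alpha_+(K)$. Moreover, $\|\nu\|\le C\alpha_+(K)$ for every positive measure $\nu$ on $K$ such that $c^2(\nu)\le\|\nu\|$, $\nu(D(x,r))\le r$ for all $x$ and $r$, and $\nu(D(x,r))/r\to0$ as $r\to0$ for every $x$.
* **(F3)** (Melnikov–Verdera [MV]; see [T3, Chapters 3–4].) If $\nu\ge0$ has compact support and $|\mathcal C\nu|\le1$ a.e., then $\nu(D(x,r))\le r$ for all discs, and $c^2(\nu)\le C\|\nu\|$. In particular $\nu\le\mathcal H^1$.
* **(F4)** (David–Léger [L].) If a Borel set $Z$ has $\mathcal H^1(Z)<\infty$ and $c^2(\mathcal H^1|_Z)<\infty$, then countably many rectifiable curves cover $\mathcal H^1$-almost all of $Z$.
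* **(F5)** (Classical; see [Ma, Chapter 19].) If $\mathcal H^1(K)<\infty$, then every bounded holomorphic function on $\hat{\mathbb C}\setminus K$ vanishing at $\infty$ is the Cauchy transform of a complex measure on $K$.

Let $\mathcal R$ be the family of countable unions of compact rectifiable curves.

**Lemma 6.1.** *For every compact $K$ there is $\Lambda\in\mathcal R$ with $\gamma(K\setminus\Lambda)\le C\alpha_+(K)$, where $C$ is absolute.*

*Proof.* Let $a=\inf_{\Lambda\in\mathcal R}\gamma(K\setminus\Lambda)$. The infimum is attained, since $\mathcal R$ is closed under countable unions. We may assume $a>0$.

Let $\mathcal P$ be the set of positive measures $\nu$ on $K$ with $|\mathcal C\nu|\le1$ a.e. and $\|\nu\|\ge a/(2C_1)$. It is convex, and it is compact and metrizable in the weak-* topology. We first find a member of $\mathcal P$ that vanishes on all rectifiable curves.

For $\Lambda\in\mathcal R$, let $\mathcal P_\Lambda$ be the closure of $\{\nu\in\mathcal P:\nu(\Lambda)=0\}$. It is convex, it is nonempty by (F1), and it decreases as $\Lambda$ grows. By the Lindelöf property, $\mathcal Q=\bigcap_\Lambda\mathcal P_\Lambda$ is the intersection of a countable subfamily. Hence $\mathcal Q=\mathcal P_{\Lambda_0}$ for some $\Lambda_0\in\mathcal R$. In particular $\mathcal Q\neq\emptyset$. Since $\mathcal P_{\Lambda\cup\Lambda_0}=\mathcal Q$, the measures in $\mathcal Q$ that vanish on any prescribed $\Lambda\in\mathcal R$ are dense in $\mathcal Q$.

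Let $p(\nu)=\sup_L\nu(L)$, where $L$ ranges over the images of $1$-Lipschitz maps $[0,1]\to\mathbb C$. The function $p$ is upper semicontinuous. Indeed, suppose that $\nu_k\to\nu$ and $\nu_k(L_k)\ge\varepsilon>0$. By the Arzelà–Ascoli theorem, a subsequence of $(L_k)$ converges to some such $L$. Every closed $\delta$-neighbourhood of $L$ then has $\nu$-measure at least $\varepsilon$, so $\nu(L)\ge\varepsilon$.

We claim that $\{p<\varepsilon\}$ is dense in $\mathcal Q$ for every $\varepsilon>0$. Let $O\subset\mathcal Q$ be nonempty, convex and relatively open; such sets form a base. Inductively, choose $\nu_k\in O$ vanishing on $\Lambda_1\cup\dots\cup\Lambda_{k-1}$, and choose $\Lambda_k\in\mathcal R$ of maximal $\nu_k$-measure. Maximality gives $\nu_k(L\setminus\Lambda_k)=0$ for every $L$. By (F3),
$$\sum_{k=1}^N\nu_k(L)\le\sum_{k=1}^N\mathcal H^1\Big((L\cap\Lambda_k)\setminus\bigcup_{1\le i<k}\Lambda_i\Big)\le1.$$
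So the average of $\nu_1,\dots,\nu_N$ lies in $O$ and has $p\le1/N$. This proves the claim. By Baire's theorem there is $\nu\in\mathcal Q$ with $p(\nu)=0$. This measure vanishes on every member of $\mathcal R$.

For $t>0$ let $Z_t=\{x:\limsup_{r\to0}\nu(D(x,r))/r>t\}$. The standard density estimate [Ma, Theorem 6.9] gives $\mathcal H^1|_{Z_t}\le C\nu/t$. So $Z_t$ has finite length and, by (F3), finite curvature. By (F4) and the inequality $\nu\le\mathcal H^1$, we get $\nu(Z_t)=0$. Thus $\nu$ has zero linear density $\nu$-a.e.

Choose a compact set $K'\subset K$ of points of zero density with $\nu(K')\ge\|\nu\|/2$. For a small absolute constant $\kappa>0$, the measure $\kappa\nu|_{K'}$ satisfies the conditions in (F2), by (F3). Hence $a\le2C_1\|\nu\|\le C\alpha_+(K)$. ∎

**Lemma 6.2.** *If $g\in\mathcal A(K)$ and $\sigma=\bar\partial g$, then $|\sigma|$ vanishes on Borel sets of $\sigma$-finite length.*

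*Proof.* By regularity, it suffices to show that $\sigma(A)=0$ for every compact $A$ of finite length. Translate the dyadic grid so that all its lines are $|\sigma|$-null. For a dyadic square $Q$, mollification and Green's formula give
$$\sigma(Q)=\frac1{2\pi i}\oint_{\partial Q}g\,dz,\qquad\text{so}\qquad|\sigma(Q)|\le C\,\operatorname{side}(Q)\,\operatorname{osc}_{\overline Q}\,g.$$
Cover $A$ by disjoint half-open dyadic squares that meet $A$, have side at most $\delta$, and have total side length at most $C(\mathcal H^1(A)+1)$. Since $g$ is uniformly continuous, the $\sigma$-measure of their union tends to $0$ with $\delta$. It also tends to $\sigma(A)$, because the union lies between $A$ and its $2\delta$-neighbourhood. ∎

**Proposition 6.3.** *Let $K$ be compact. For every Borel set $\Lambda$ of $\sigma$-finite length,*
$$\alpha(K)=\alpha_c(K)\le\beta(K\setminus\Lambda)\le\gamma(K\setminus\Lambda).$$
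*For some $\Lambda\in\mathcal R$, all four quantities are equal.*

*Proof.* Let $\mathcal B$ consist of the continuous $f\in\mathcal L$ with $S(f)\subset K$. By (F2), such $f$ satisfy $|f'(\infty)|\le C\|f\|\alpha_+(S(f))$. So (H) holds, with $g$ a multiple of a nearly extremal Cauchy transform for $\alpha_+(S(f))$. Proposition 5.1 gives $\alpha(K)\le\alpha_c(K)$, and the reverse inequality is trivial. The inequality $\alpha_c(K)\le\beta(K\setminus\Lambda)$ follows from Lemmas 4.1(b) and 6.2.

Now let $J$ range over the countable family of finite unions of closed discs with rational centres and radii. Let $\Lambda_J$ be given by Lemma 6.1 for $K\cap J$, and put $\Lambda=\bigcup_J\Lambda_J$. Fix a compact set $A\subset K\setminus\Lambda$, and this time let $\mathcal B=\{f\in\mathcal L:S(f)\subset A\}$.

Given $f\in\mathcal B$ and an open set $U\supset S(f)$, choose $J$ with $S(f)\subset J\subset U$. Then
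$$|f'(\infty)|\le\|f\|\,\gamma\big((K\cap J)\setminus\Lambda_J\big)\le C\|f\|\,\alpha_+(K\cap J),$$
so (H) holds again. Every function admissible for $\gamma(A)$, extended by zero on $A$, belongs to $\mathcal B$. Proposition 5.1 therefore gives $\gamma(A)\le\alpha_c(K)$. Since $A$ was arbitrary, $\gamma(K\setminus\Lambda)\le\alpha_c(K)$. ∎

## 7. Proofs of the remaining results

**Proof of Theorem C.** By Proposition 6.3 there is $\Lambda\in\mathcal R$ with $\beta(K\setminus\Lambda)=\gamma(K\setminus\Lambda)$. The set $K\cap\Lambda$ is an increasing union of compact sets $K_n$ of finite length. These sets have zero area, so (F5) and Lemma 4.1(b) give $\beta(K_n)=\gamma(K_n)$. By Theorem B,
$$\gamma(K\cap\Lambda)=\lim_n\gamma(K_n)\le\beta(K\cap\Lambda).$$
Lemma 4.2 now yields $\beta(K)=\gamma(K)$. Lemma 4.1(a) supplies the required measures. ∎

**Proof of Theorem D.** The formula for $\alpha(K)$ is Proposition 6.3. Let $\mathcal D$ be the cone of finite, compactly supported positive measures that vanish on sets of finite length. We claim that for every Borel set $E$,
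$$\alpha(E)=\sup\{\Gamma[\mu]:\mu\in\mathcal D,\ \mu(\mathbb C\setminus E)=0\}.\tag{7.1}$$
The inequality "$\le$" follows from $\alpha=\alpha_c$ and Lemmas 4.1(b) and 6.2. For "$\ge$", we may assume by (4.1) that $K=\operatorname{supp}\mu\subset E$. Take $\Lambda\in\mathcal R$ giving equality in Proposition 6.3. Since $\mu(\Lambda)=0$, we have $\Gamma[\mu]\le\beta(K\setminus\Lambda)=\alpha(K)$. This proves (7.1).

Let $\mu,\mu_0\in\mathcal D$ be carried by $E\cup F$ and $E\cap F$ respectively. By (4.1) and (7.1),
$$\Gamma[\mu]+\Gamma[\mu_0]\le\Gamma[\mu_0+\mu|_E]+\Gamma[\mu_0+\mu|_{F\setminus E}]\le\alpha(E)+\alpha(F).$$
Taking suprema proves strong subadditivity.

Finally, suppose that $E_n\uparrow E$ are Borel sets and that $\mu\in\mathcal D$ is carried by $E$. Then $\Gamma[\mu]\le\alpha(E_n)+\mu(E\setminus E_n)$ by (4.1). Hence $\alpha(E_n)\uparrow\alpha(E)$. ∎

**Proof of Corollary E.** We use a duality argument of the kind introduced by Havinson [H]. For a measure $\sigma$ on $K$,
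$$\int R\,d\sigma=-\sum_ja_j\,\mathcal C\sigma(p_j).$$
So if $|\mathcal C\sigma|\le1$ off $K$, then $|\sigma(K)|\le r_\varepsilon(K)+\varepsilon\|\sigma\|$. Letting $\varepsilon\to0$ and using Theorem C gives $\gamma(K)\le\lim_{\varepsilon\to0}r_\varepsilon(K)$.

Conversely, suppose that $0<t<r_\varepsilon(K)$. Then the constant $1$ is not in the closure in $C(K)$ of the convex balanced set of those $R$ with poles off $K$ and $\sum|a_j|\le t$. By the Hahn–Banach theorem there is a measure $\sigma$ on $K$ with
$$|\sigma(K)|>t\sup_{p\notin K}|\mathcal C\sigma(p)|.$$
Hence $\gamma(K)>t$. Thus $r_\varepsilon(K)\le\gamma(K)$ for every $\varepsilon>0$. ∎

## References

[AP] K. Astala and L. Päivärinta, *Calderón's inverse conductivity problem in the plane*, Ann. of Math. 163 (2006), 265–299.

[C] G. Choquet, *Theory of capacities*, Ann. Inst. Fourier 5 (1954), 131–295.

[D] A. M. Davie, *Bounded limits of analytic functions*, Proc. Amer. Math. Soc. 32 (1972), 127–133.

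[DM] C. Dellacherie and P.-A. Meyer, *Probabilities and Potential*, North-Holland, 1978.

[H] S. Ya. Havinson, *Analytic capacity of sets, joint nontriviality of various classes of analytic functions and the Schwarz lemma in arbitrary domains*, Mat. Sb. 54(96) (1961), 3–50.

[L] J.-C. Léger, *Menger curvature and rectifiability*, Ann. of Math. 149 (1999), 831–869.

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[Me] M. S. Melnikov, *Analytic capacity: discrete approach and curvature of measure*, Sb. Math. 186 (1995), 827–846.

[MV] M. S. Melnikov and J. Verdera, *A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs*, Internat. Math. Res. Notices (1995), 325–331.

[MMP] A. Messager, S. Miracle-Solé and C. Pfister, *Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model*, Comm. Math. Phys. 58 (1978), 19–29.

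[Mu] T. Murai, *A Real Variable Method for the Cauchy Transform, and Analytic Capacity*, Lecture Notes in Math. 1307, Springer, 1988.

[PR] S. Pouliasis and T. Ransford, *On the harmonic measure and capacity of rational lemniscates*, arXiv:1510.08124.

[Sa] A. D. Sarkar, *Subadditivity of analytic capacity*, arXiv:2612.12389.

[Sm] E. P. Smith, *The Garabedian function of an arbitrary compact set*, Pacific J. Math. 51 (1974), 289–300.

[Su] N. Suita, *On subadditivity of analytic capacity for two continua*, Kodai Math. J. 7 (1984), 73–75.

[T1] X. Tolsa, *Painlevé's problem and the semiadditivity of analytic capacity*, Acta Math. 190 (2003), 105–149.

[T2] X. Tolsa, *The semiadditivity of continuous analytic capacity and the inner boundary conjecture*, Amer. J. Math. 126 (2004), 523–567.

[T3] X. Tolsa, *Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calderón–Zygmund Theory*, Birkhäuser, 2014.

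[Ve] I. N. Vekua, *Generalized Analytic Functions*, Pergamon, 1962.

[Vi] A. G. Vitushkin, *The analytic capacity of sets in problems of approximation theory*, Russian Math. Surveys 22:6 (1967), 139–200.

[Y1] M. Younsi, *On the analytic and Cauchy capacities*, arXiv:1411.7263.

[Y2] M. Younsi, *Analytic capacity: computation and related problems*, arXiv:1705.02912.

[YR] M. Younsi and T. Ransford, *Computation of analytic capacity and applications to the subadditivity problem*, arXiv:1209.3326.

[Z] D. Zhong, *Smith's slope problem and finite variations of analytic capacity*, arXiv:2611.38513.
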